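\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\proofpart}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\nobreak\smallskip}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Ca}{\mathcal{C}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Shift invariant subspaces in growth spaces with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the shift invariant subspaces generated by Nevanlinna class functions in every radial growth space and every radially weighted Bergman space on the unit disc. Nothing is assumed about the regularity of the weight or its rate of decay. The subspace is determined by the zeros of the generator and by the part of its singular measure on which an explicit nonlinear potential is finite. The criterion contains both the Korenblum--Roberts Theorem and the Beurling--Nikolskii Theorem. Among Dini-regular weights, we determine exactly when it reduces to the familiar entropy condition. It does not for $\exp(-t^{-\alpha})$, $0<\alpha<1$. Finally, again for every weight, we characterize all cyclic vectors of the associated growth algebra, whether or not they belong to the Nevanlinna class.
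\end{abstract}
\maketitle

\section{Introduction}
\subsection{Basic notions}
By a \emph{weight} we mean any continuous non-decreasing function $w:[0,1]\to[0,1]$ which vanishes at $0$ and nowhere else. We write $\Lambda=\log(1/w)$. The growth space $\G_w$ consists of the analytic functions $g$ in the unit disc $\D$ with $w(1-|z|)g(z)\to0$ as $|z|\to1$, normed by
\[
\|g\|_{\G_w}=\sup_{z\in\D}w(1-|z|)|g(z)|.
\]
Let $m$ be normalized Lebesgue measure on the unit circle $\T$. For $0<p<\infty$, the Bergman space $A^p_w$ is defined by
\[
\|g\|^p_{A^p_w}=\int_0^1\int_\T|g((1-t)\zeta)|^p\,dm(\zeta)\,dw(t)<\infty.
\]
The Bergman space of any integrable radial density without compact support in $\D$ has this form, with $w(t)$ proportional to the mass of $\{1-|z|<t\}$. Throughout, $X$ stands for $\G_w$ or $A^p_w$, and $[f]_X$ is the closure in $X$ of the polynomial multiples of $f$. We call $f$ \emph{cyclic} if $[f]_X=X$, or equivalently if $1\in[f]_X$.

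Measures on $\T$ are finite and positive. For such a measure $\mu$ we put
\[
V_\mu(z)=\int_\T\frac{d\mu(\zeta)}{|\zeta-z|^2}\quad(z\in\overline\D),\qquad P\mu(z)=\int_\T P_z\,d\mu=(1-|z|^2)V_\mu(z)\quad(z\in\D),
\]
where $P_z$ is the Poisson kernel. If $\mu$ is singular, $S_\mu$ is the singular inner function with $|S_\mu|=e^{-P\mu}$. Its angular derivative satisfies $|S_\mu'|=2V_\mu$ on $\T$, see \cite{AC}. A non-zero function in the Nevanlinna class $\N$ factors as $f=\mathcal O_fBS_\mu/S_\nu$, with $\mathcal O_f$ outer, $B$ a Blaschke product and $\mu\perp\nu$. We call $BS_\mu$ the \emph{inner numerator} of $f$. The Smirnov class is denoted by $\N_+$.

\subsection{Previous work}
A closed set $E\subset\T$ of measure zero has \emph{finite $w$-entropy} if $\int_\T\Lambda(d_E)\,dm<\infty$, where $d_E$ is the normalized arc distance to $E$. For $w(t)=t^\alpha$, Korenblum \cite{Kor77,Kor81} and Roberts \cite{Rob} proved that $S_\mu$ is cyclic exactly when $\mu$ vanishes on all such sets. Generators in $\N$ were treated in \cite{BBC,Bou,HKZ}, and other regular weights in \cite{BEK,Han}.

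Our starting point is the main theorem of Limani \cite{Lim}. It concerns weights which are powers of a modulus of continuity and satisfy
\begin{equation}\label{A1}
\Lambda(t^2)\asymp\Lambda(t).
\end{equation}
It states that, for $f\in\G_w\cap\N$, the subspace $[f]_{\G_w}$ is determined by $B$ and by the part of $\mu$ which lives on a countable union of sets of finite $w$-entropy. Later, Bergqvist, Limani and Malman \cite{BLM} showed that the entropy condition is sufficient for cyclicity when $\Lambda$ is doubling and \emph{Dini-regular}, that is,
\begin{equation}\label{Dini}
\int_0^t\Lambda(x)\,dx\lesssim t\Lambda(t)\qquad\text{for small }t.
\end{equation}

For rapidly decaying weights the relevant condition is
\begin{equation}\label{BN}
\int_0^1\sqrt{\Lambda(t)/t}\;dt=\infty.
\end{equation}
Under convexity assumptions, Beurling \cite{Beu} and Nikolskii \cite{Nik} showed that \eqref{BN} decides whether all bounded zero-free functions are cyclic. Borichev, El-Fallah and Hanine \cite{BEH} removed these assumptions in the case of a point mass. For general measures, the results in \cite{EKS,BLM} require a stronger condition, of the type $\int_0^1\Lambda=\infty$. Between the two regimes lie the weights $\exp(-t^{-\alpha})$, $0<\alpha<1$, for which the problem is left open in \cite[Section 4.3]{Lim}.

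\subsection{Main results}
We attach to $w$ the function
\[
\Phi(s)=\Phi_w(s)=-\log\sup_{0<r<1}r^sw(1-r),\qquad s\ge0,
\]
so that $\|z^n\|_{\G_w}=e^{-\Phi(n)}$. It is concave and non-decreasing, and $\Phi'$ denotes its right derivative. For $\mu\neq0$ define the potential
\[
W_\mu(\zeta)=\int_0^1\Phi'\big(V_\mu(r\zeta)\big)\frac{dr}{(1-r)^2},\qquad\zeta\in\T,
\]
and split $\mu$ as
\begin{equation}\label{PC}
\mu=\mu_P+\mu_C,\qquad\mu_P=\mu|_{\{W_\mu<\infty\}},\qquad\mu_C=\mu|_{\{W_\mu=\infty\}}.
\end{equation}

\begin{thm}\label{main}
Let $w$ be any weight, and let $X$ be $\G_w$ or $A^p_w$, $0<p<\infty$. Suppose that $f=\mathcal O_fBS_\mu/S_\nu$ belongs to $X\cap\N$.
\begin{enumerate}
\item[(i)] We have $[f]_X=[BS_{\mu_P}]_X$. A non-zero $g\in X\cap\N$ belongs to this subspace if and only if $BS_{\mu_P}$ divides the inner numerator of $g$.
\item[(ii)] We have $\nu_P=0$, and $S_\nu$ is cyclic in $X$.
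\end{enumerate}
In particular, $f$ is cyclic in $X$ if and only if it has no zeros in $\D$ and $\mu_P=0$.
\end{thm}

For singular inner functions the criterion can also be expressed through derivatives.

\begin{cor}\label{KR}
For any weight $w$ and any singular measure $\mu\neq0$, the following are equivalent:
\begin{enumerate}
\item[(a)] $S_\mu$ is cyclic in $X$;
\item[(b)] $W_\mu=\infty$ almost everywhere with respect to $\mu$;
\item[(c)] $\int_\T\Phi(|\Theta'|)\,dm=\infty$ for every non-constant inner divisor $\Theta$ of $S_\mu$.
\end{enumerate}
\end{cor}

For $w(t)=\exp(-t^{-\alpha})$ we have $\Phi(s)\asymp s\Phi'(s)\asymp s^{\alpha/(1+\alpha)}$ for large $s$. Thus $S_\mu$ is cyclic if and only if
\[
\int_0^1\Big((1-r)^\alpha\log\frac1{|S_\mu(r\zeta)|}\Big)^{-\frac1{1+\alpha}}\frac{dr}{1-r}=\infty\qquad\text{for $\mu$-a.e. }\zeta,
\]
or equivalently, no non-constant inner divisor of $S_\mu$ has derivative in $L^{\alpha/(1+\alpha)}(\T)$. For $\Phi(s)\asymp\log s$, the equivalence of (c) with the entropy condition goes back to Cullen and Ivrii, see \cite{Ivr,IN}. Powers of the logarithm are treated in \cite{BaN}.

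The next consequence removes the convexity assumptions of Beurling and Nikolskii for arbitrary measures. This gap is pointed out in \cite{BLM}.

\begin{cor}\label{corBN}
For any weight $w$, every zero-free function in $X\cap\N$ is cyclic in $X$ if and only if \eqref{BN} holds.
\end{cor}

We now compare \eqref{PC} with entropy. For large $n$, choose $t_n$ with $\Lambda(t_n)=2^n$, and consider the condition
\begin{equation}\label{ent}
\sum_n\frac{t_{n+k}}{t_n}<\infty\qquad\text{for some }k\ge1.
\end{equation}

\begin{thm}\label{entropy}
Let $w$ be a weight.
\begin{enumerate}
\item[(i)] The measure $\mu_P$ is always concentrated on a countable union of sets of finite $w$-entropy.
\item[(ii)] If \eqref{ent} holds, then $\mu_C$ always vanishes on sets of finite $w$-entropy.
\item[(iii)] If \eqref{Dini} holds and \eqref{ent} fails, then some set of finite $w$-entropy supports a probability measure $\mu$ for which $S_\mu$ is cyclic in $X$.
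\end{enumerate}
\end{thm}

Condition \eqref{A1} gives $t_{n+k}\le t_n^2$ for some $k$, and hence implies \eqref{ent}. So Theorems \ref{main} and \ref{entropy} contain the main theorem of \cite{Lim}. Part (i) shows that the entropy condition is sufficient for cyclicity for every weight.

The threshold is visible in the family
\[
\log\Lambda(t)=\frac{\log(1/t)}{(\log\log(1/t))^{\gamma}},\qquad\gamma>0,\quad t\text{ small}.
\]
Here $\log(t_n/t_{n+k})\sim k\log2\,(\log n)^\gamma$, so entropy describes cyclicity if and only if $\gamma\ge1$. For $w(t)=\exp(-t^{-\alpha})$, $0<\alpha<1$, the ratios $t_{n+k}/t_n$ do not depend on $n$, and the entropy description is false. For these last weights, a measure with property (c) on a set of finite entropy was recently constructed by Fang and He \cite{FH}, in their study of inner functions with derivative in $H^p$. Their example can be combined with Corollary \ref{KR} to give this case of (iii).

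\subsection{Beyond the Nevanlinna class}
In a fixed space, cyclicity of general functions is not governed by inner factors: the Bergman space contains invertible functions which are not cyclic \cite{BH}. As in the work of Beurling and Korenblum, we therefore pass to an algebra. Put
\[
w_n(t)=w(t/n)^n,\qquad\K_w=\bigcup_{n\ge1}\G_{w_n},
\]
with the locally convex inductive limit topology. If $\Lambda$ is doubling, then $\K_w=\bigcup_n\G_{w^n}$.

\begin{thm}\label{algebra}
Let $w$ be any weight and $f\in\K_w$. The following are equivalent:
\begin{enumerate}
\item[(a)] $f$ is cyclic in $\K_w$;
\item[(b)] $f$ is cyclic in $\G_{w_n}$ for some $n$;
\item[(c)] $f$ has no zeros in $\D$, and $f/S_\nu\notin\K_w$ for every singular measure $\nu$ with $\nu_P\neq0$.
\end{enumerate}
If \eqref{BN} holds, every zero-free function in $\K_w$ is cyclic.
\end{thm}

For $w(t)=t$ this is a form of Korenblum's description of the cyclic vectors in $A^{-\infty}$ \cite{Kor77}, which Hanine \cite{Han} extended to a range of regular weights. Their proofs use premeasures, while ours does not.

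\subsection{Methods and organization}
Section 2 proves cyclicity. It uses the resolvent transform of Carleman, Gelfand and Domar, which was applied to a point mass in \cite{BEH}. The main new step is Proposition \ref{extract}, which produces a non-cyclic part of a measure from a harmonic measure. Section 3 proves that $S_{\mu_P}$ persists under limits, by extending to general measures the comparison argument of Keldysh for a point mass (see \cite{Nik,BEH}). Theorems \ref{main} and \ref{entropy} and the corollaries are proved in Section 4, and Theorem \ref{algebra} in Section 5.

\section{Cyclic singular inner functions}
The aim of this section is the following result.

\begin{thm}\label{cyc}
If $w$ is a weight and $\mu$ is a singular measure with $\mu_P=0$, then $S_\mu$ is cyclic in $\G_w$.
\end{thm}

\subsection{Preliminaries on weights}
Polynomials are dense in $X$, and convergence in $X$ implies locally uniform convergence. Conversely, a locally uniformly convergent sequence dominated by $C|f|$, with $f\in X$, converges in $X$. Hence $fH^\infty\subseteq[f]_X$. Also $[\mathcal Of]_X=[f]_X$ for every bounded outer function $\mathcal O$, as one sees on multiplying by the outer functions of modulus $\min(n,1/|\mathcal O|)$.

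The formula
\begin{equation}\label{inf}
\Phi(s)=\inf_{0<r<1}\big(\Lambda(1-r)+s\log(1/r)\big)
\end{equation}
shows that $\Phi$ is non-negative, unbounded and $o(s)$. For $s>0$ the infimum is attained at some $r_s$, and $r_s\to1$ as $s\to\infty$. Concavity gives $\Phi(Cs)\le C\Phi(s)$ for $C\ge1$. From \eqref{inf} we also get
\begin{equation}\label{Phi}
\Phi(s)\ge\min(\Lambda(t),st)\quad(0<t\le1),\qquad\Phi(s)\le\Lambda(t)+2st\quad(0<t\le\tfrac12).
\end{equation}
Moreover,
\begin{equation}\label{invar}
\Phi_{w^a}(s)=a\Phi(s/a),\qquad\Phi(s)\le\Phi_{w_n}(s)\le2n\Phi(s)\quad\text{for large }s.
\end{equation}
For the last inequality, take $1-r=n(1-r_s)$ in the formula for $\Phi_{w_n}$.

We shall need a convex substitute for $\Lambda$. For $t,a>0$ put
\[
\lambda(t)=\sup_{s\ge0}(\Phi(s)-st),\qquad L_a(z)=a\lambda\Big(\frac{1-|z|}a\Big).
\]
The function $\lambda$ is non-negative, convex and non-increasing, with $\lambda(0+)=\infty$. Thus $L_a$ is continuous and subharmonic in $\D$, and
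\begin{equation}\label{La}
cL_a\le L_{ca}\quad(c\ge1),\qquad a\Phi(s)\le L_a(z)+s(1-|z|).
\end{equation}
Let $\X_a$ be the growth space with weight $e^{-L_a}$. Since $\lambda(t)\le\Lambda(1-e^{-t})$, we have continuous inclusions
\begin{equation}\label{incl}
\X_{1/2}\subseteq\G_w,\qquad\X_n\subseteq\G_{w_{2n}}\quad(n\ge1).
\end{equation}
In the other direction,
\begin{equation}\label{three}
\|g\|_{\G_w}\le1\quad\Longrightarrow\quad\log|g|\le L_1.
\end{equation}
Indeed, given $z\ne0$, the three circles theorem provides $s\ge0$ such that $r^{-s}\max_{|\xi|=r}|g(\xi)|$ is smallest at $r=|z|$. Then $\log|g(z)|\le\Phi(s)-s\log(1/|z|)\le L_1(z)$.

Let $D_z$ be the disc with centre $z$ and radius $(1-|z|)/4$. Integration in polar coordinates gives, for $\psi\ge0$ on $\T$,
\begin{equation}\label{avg}
\frac1{|D_z|}\int_{D_z}\psi(z'/|z'|)\,dA(z')\lesssim P\psi(z).
\end{equation}
This lets us pass from integral means to pointwise bounds at the cost of an outer factor.

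\begin{lemma}\label{means}
Let $0<p<\infty$, and let $g$ be analytic with $w(1-r)\int_\T|g(r\zeta)|^pdm\le1$ for $0\le r<1$. Then there is $\psi\ge0$ with $\|\psi\|_{L^2}\le C_p$ such that
\[
\log|g(z)|\le\frac2p\Lambda\Big(\frac{1-|z|}2\Big)+P\psi(z),\qquad z\in\D.
\]
\end{lemma}
\begin{proof}
For $k\ge1$ let $N_k(\zeta)=\sup\{|g(r\zeta)|:\Lambda(1-r)\le k\}$, with $\sup\emptyset=0$. The Hardy--Littlewood maximal theorem gives $\int N_k^p\,dm\lesssim e^k$. Hence $N=\sup_ke^{-2k/p}N_k$ satisfies $\int N^pdm\lesssim1$, and
\[
\log|g(r\zeta)|\le\tfrac2p(\Lambda(1-r)+1)+\log^+N(\zeta).
\]
Average over $D_z$, and use the subharmonicity of $\log|g|$ together with \eqref{avg}.
\end{proof}

\subsection{A structure theorem for singular measures}
We say that $\nu$ has \emph{finite energy} if
\[
\E(\nu)=\int_\T\Phi(V_\nu)\,dm<\infty.
\]
Such a measure is singular, since $P\nu$ has radial limit zero wherever $V_\nu<\infty$. Finite energy passes to smaller measures and to constant multiples. By \eqref{invar}, the weights $w$, $w^a$ and $w_n$ have the same measures of finite energy.

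The next result is in the spirit of Wolff's inequality \cite{HW}. A related pointwise necessary condition, for measures on Beurling--Carleson sets, appears in \cite[Section 3]{IN}.

\begin{prop}\label{structure}
Let $\mu$ be a singular measure. If $\nu\le\mu$ has finite energy, then $\nu\le\mu_P$. Conversely, $\mu_P=\sum_j\mu|_{E_j}$ for countably many disjoint compact sets $E_j$ such that each $\mu|_{E_j}$ has finite energy.
\end{prop}
\begin{proof}
For $x\in\T$ and $t\ge0$ let
\[
v_\mu(x,t)=\int_\T\frac{d\mu(\zeta)}{|\zeta-x|^2+t^2}.
\]
From $|\zeta-rx|^2=(1-r)^2+r|\zeta-x|^2$ and the triangle inequality we obtain
\begin{gather}
v_\mu(x,t)\le V_\mu((1-t)x)\le17v_\mu(x,t),\qquad0\le t\le1,\label{v1}\\
v_\mu(x,t)\ge\tfrac12v_\mu\big(y,\sqrt{|x-y|^2+t^2}\big),\qquad v_\mu(x,t)\le3v_\mu(y,t)\ \text{ if }|x-y|\le t.\label{v2}
\end{gather}
For $\mu\ne0$ and $0\le\delta\le1$, differentiation in $t$ gives
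\begin{equation}\label{ftc}
\Phi(v_\mu(x,\delta))-\Phi(v_\mu(x,1))=\int_\delta^1\Phi'(v_\mu(x,t))\int_\T\frac{2t\,d\mu(y)}{(|x-y|^2+t^2)^2}\,dt.
\end{equation}

\proofpart{1}{Finite energy implies a finite potential.}
Apply \eqref{ftc} to $\nu$ with $\delta=0$, integrate in $x$, and keep only the region $|x-y|\le t$. As $\Phi'$ is non-increasing, \eqref{v2} yields
\[
\E(\nu)\gtrsim\int_\T\int_0^1\Phi'(3v_\nu(y,t))\frac{dt}{t^2}\,d\nu(y).
\]
If $\nu$ has finite energy, so do its multiples. Hence, for every $c>0$,
\begin{equation}\label{wolff}
\int_0^1\Phi'(cv_\nu(y,t))\frac{dt}{t^2}<\infty\qquad\text{for $\nu$-a.e. }y.
\end{equation}
By \eqref{v1} we get $W_\mu\le W_\nu<\infty$ $\nu$-a.e., so $\nu\le\mu_P$.

\proofpart{2}{A finite potential gives a piece of finite energy.}
By exhaustion, it suffices to show that every Borel set $A\subseteq\{W_\mu\le M\}$ with $\mu(A)>0$ contains a compact set $E$ with $\mu(E)>0$ and $\E(\mu|_E)<\infty$.

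By the differentiation theorem for measures, there are a compact $E\subseteq A$ with $\mu(E)>0$ and a constant $C$ such that $\mu(I)\le C\mu(A\cap I)$ for all arcs $I$ centred on $E$. Given $x\in\T$, let $\zeta$ be a nearest point of $E$ and put $d(x)=|x-\zeta|$. For $t\ge d(x)$, the kernel in \eqref{ftc} is comparable to $t(|\zeta-y|^2+t^2)^{-2}$, which decreases with $|\zeta-y|$. Its $\mu$-integral over $\T$ is therefore at most a constant times its $\mu$-integral over $A$.

Now $V_{\mu|_E}(x)\le2v_\mu(x,d(x))$. Applying \eqref{ftc} to $34\mu$, we find
\[
\E(\mu|_E)\lesssim1+\int_A\int_\T\int_0^1\Phi'(34v_\mu(x,t))\frac{t\,dt\,dm(x)}{(|x-y|^2+t^2)^2}\,d\mu(y).
\]
For fixed $x$ and $y$, substitute $\rho=(|x-y|^2+t^2)^{1/2}$, so that $t\,dt=\rho\,d\rho$. The region $\rho>1$ contributes a finite amount, because $v_\mu\ge\mu(\T)/5$ for $t\le1$. For $\rho\le1$, the estimates \eqref{v1} and \eqref{v2} give $34v_\mu(x,t)\ge V_\mu((1-\rho)y)$. Since $m\{x:|x-y|\le\rho\}\lesssim\rho$, we conclude that
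\[
\E(\mu|_E)\lesssim1+\int_AW_\mu\,d\mu<\infty.\qedhere
\]
\end{proof}

Thus $\mu_P$ is the supremum of the measures $\nu\le\mu$ of finite energy. It follows that $(\mu_C)_P=0$, that $(c\mu)_P=c\mu_P$, and that $\mu_P$ is unchanged when $w$ is replaced by $w^a$ or $w_n$.

\subsection{The resolvent transform}
Here and in the next subsection, $f$ need not belong to $\N$. Fix $a>0$, and let $f$ be analytic and zero-free, with $u=\log|f|\le L_a$. The function $-u-L_{6a}$ is superharmonic. By the minimum principle, each component $\Omega$ of $\{-u>L_{6a}\}$ is simply connected.

We call $h$ an \emph{obstruction} for $f$ if, for one such component,
\[
h\text{ is harmonic in }\Omega,\qquad0<h\le-u-L_{6a}\ \text{ in }\Omega,\qquad h=0\ \text{ in }\D\setminus\Omega.
\]
An obstruction is continuous and subharmonic in $\D$.

\begin{prop}\label{resolvent}
If $f$ is not cyclic in $\X_{200a}$, then $f$ has an obstruction.
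\end{prop}
\begin{proof}
We use only that $\lambda$ is non-negative, convex, non-increasing and unbounded. Replacing it by $a\lambda(\cdot/a)$, we may assume $a=1$. With $t=1-|z|$, the harmonic function $\lambda(t/2)-u$ is non-negative in the disc of radius $t/2$ about $z$. Harnack's inequality gives
\begin{equation}\label{harnack}
-\tfrac13u(z)-\tfrac23\lambda(t/2)\le-u(z')\le-3u(z)+2\lambda(t/2),\qquad z'\in D_z.
\end{equation}

\proofpart{1}{An annihilating measure.}
Put $L=L_{10}$. For all integers $k\ge k_0$, with $k_0$ large, choose $r_k\ge1/2$ with $L(r_k)=k$. Let $\mathcal H$ be the Hilbert space of analytic functions with
\[
\|g\|^2=\sum_{k\ge k_0}e^{-10k}\int_\T|g(r_k\zeta)|^2dm<\infty.
\]
It contains $f$, as $|f|\le e^L$.

Suppose that $p_nf\to1$ in $\mathcal H$ for some polynomials $p_n$. Lemma \ref{means}, with $p=2$ and the weight $e^{-10L}$, gives $\log|p_nf|\le L_{100}+P\psi_n$, where the $\psi_n\ge0$ are bounded in $L^2$. We may assume that $\psi_n\to\psi$ weakly. Let $H_n$ and $H$ be the outer functions with moduli $e^{-\psi_n}$ and $e^{-\psi}$. Then $H_np_nf\to H$ locally uniformly and $|H_np_nf|\le e^{L_{100}}$, so the convergence holds in $\X_{200}$. As $H$ is bounded and outer, $f$ is then cyclic in $\X_{200}$, contrary to the hypothesis.

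Hence some $g\in\mathcal H$ is orthogonal to all polynomial multiples of $f$, but not to $1$. Let $\eta_k$ be the measure on the circle $|\xi|=r_k$ with density $e^{-10k}\overline g$ with respect to normalized arc length. Write $\|\eta_k\|_2$ for the $L^2$ norm of this density, and put $\eta=\sum_k\eta_k$. Then
\[
\|\eta_k\|_2\lesssim e^{-5k},\qquad\int pf\,d\eta=0\ \text{ for all polynomials }p,\qquad\int d\eta\ne0.
\]

\proofpart{2}{Estimates of the transform.}
Write $\Ca\tau(z)=\int(\xi-z)^{-1}d\tau(\xi)$. The function
\[
R(z)=\frac1{f(z)}\int\frac{f(z)-f(\xi)}{\xi-z}\,d\eta(\xi)
\]
is analytic in $\D$, and $R=\Ca\eta-\Ca(f\eta)/f$ off the circles $|z|=r_k$.

Suppose that $\tau$ has an $L^2$ density on one of these circles. Let $\tau^*(\zeta)$ be the supremum of $|\Ca\tau|$ on the ray through $\zeta$, the circle itself being omitted. The maximal theorem for $H^2$, applied on both sides of the circle, gives $\|\tau^*\|_{L^2}\lesssim\|\tau\|_2$.

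Since $3L$ is convex and non-decreasing in $\log r$, it has a supporting line of non-negative slope at $\log r_j$. Rounding this slope up, we get an integer $n_j\ge0$ with
\[
(r_k/r_j)^{n_j}\le2e^{3(k-j)}\qquad\text{for all }k\ge k_0.
\]
The measures $\tau_{jk}=(\xi/r_j)^{n_j}f\eta_k$ thus satisfy $\|\tau_{jk}\|_2\lesssim e^{-3j-k}$, and so
\[
N=\sum_k\eta_k^*+\sum_{j,k}e^{2j}\tau_{jk}^*\in L^2(\T).
\]
As $f\eta$ annihilates the polynomial $(\xi^{n_j}-z^{n_j})/(\xi-z)$, we have $\Ca(f\eta)(z)=(r_j/z)^{n_j}\sum_k\Ca\tau_{jk}(z)$. We use this identity for $r_j<|z|<r_{j+1}$. It follows that, for $|z|>r_{k_0}$ off the circles,
\begin{equation}\label{R}
|\Ca\eta(z)|\le N(z/|z|),\qquad|R(z)-\Ca\eta(z)|\le e^2N(z/|z|)\,e^{-u(z)-2L(z)}.
\end{equation}

\proofpart{3}{The function $R$ is not in $\N_+$.}
If $-u\ge L$ on a final segment of the radius to $\zeta$, then \eqref{harnack} shows that $f\to0$ in a Stolz angle at $\zeta$. By the Lusin--Privalov uniqueness theorem, this happens only on a null set. So for a.e.\ $\zeta$ there is a sequence $r\to1$, avoiding the $r_k$, along which $-u(r\zeta)<L(r\zeta)$. By \eqref{R} and dominated convergence, along this sequence
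\[
R(r\zeta)\to F(\zeta):=\sum_k\Ca\eta_k(\zeta).
\]
The series converges in $L^2(\T)$, and $\int\zeta F\,dm=-\int d\eta\ne0$. If $R$ were in $\N_+$, it would belong to $H^2$ and have boundary function $F$. The integral $\int\zeta F\,dm$ would then vanish, a contradiction.

\proofpart{4}{Construction of the obstruction.}
By \eqref{R},
\[
\log|R(z')|\le C+\log^+N(z'/|z'|)+(-u(z')-2L(z'))^+\qquad\text{for a.e. }z'\in\D.
\]
For $z'\in D_z$ we have $L(z')\ge10\lambda(t/8)$, so \eqref{harnack} gives
\[
-u(z')-2L(z')\le-3u(z)-18\lambda(t/8)\le3(-u(z)-L_6(z)).
\]
Averaging over $D_z$ and using \eqref{avg}, we obtain $\log|R|\le P\psi+3(-u-L_6)^+$ for some $\psi\in L^1$. The subharmonic function $h_0=\frac13(\log|R|-P\psi)^+$ is therefore at most $(-u-L_6)^+$. By Step 3 it is not identically zero.

Choose a component $\Omega$ of $\{-u>L_6\}$ on which $h_0\not\equiv0$. There $h_0$ lies below the superharmonic function $-u-L_6$, and hence so does its least harmonic majorant in $\Omega$. This majorant, extended by zero, is an obstruction.
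\end{proof}

\subsection{Extracting a measure of finite energy}

\begin{prop}\label{extract}
Suppose that an obstruction $h$ has a harmonic majorant in $\D$, and let $P\nu$ be the least one. Then there is a compact set $E$ with $\nu(E)>0$ and $\E(\nu|_E)<\infty$.
\end{prop}
\begin{proof}
Let $\varphi:\D\to\Omega$ be a conformal map and $z_0=\varphi(0)$.

\proofpart{1}{Sweeping out the harmonic measure of $\Omega$.}
We have $L_{6a}<-u$ in $\Omega$, and $L_{6a}\to\infty$ at $\T$. Fatou's lemma therefore shows that the radial limits of $\varphi$ satisfy
\begin{equation}\label{inside}
\varphi(\xi)\in\partial\Omega\cap\D\ \text{ for a.e. }\xi,\qquad\int_\T L_{6a}\circ\varphi\,dm\le-u(z_0).
\end{equation}
This holds for every obstruction, with or without a harmonic majorant.

Let $\sigma$ be the image of $m$ under $\varphi$, a probability measure on $\D$, and put $b(x)=\int P_z(x)\,d\sigma(z)$. For $g\in C(\T)$ we have $\int gb\,dm=\int Pg\,d\sigma=Pg(z_0)$. Hence $b=P_{z_0}$ $m$-a.e. On the other hand, $h$ vanishes on $\partial\Omega\cap\D$. Fatou's lemma, applied to the non-negative harmonic function $(P\nu-h)\circ\varphi$, gives
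\[
\int b\,d\nu=\int P\nu\,d\sigma\le P\nu(z_0)-h(z_0)<\int P_{z_0}\,d\nu.
\]
Thus $b<P_{z_0}$ on a set of positive $\nu$-measure.

\proofpart{2}{Localization.}
Let $b_\varepsilon(x)=\int_{1-|z|<\varepsilon}P_z(x)\,d\sigma(z)$. As $\varepsilon\to0$, this tends to zero wherever $b$ is finite. We can therefore find $\delta,\varepsilon>0$ and a compact set $E$ with $\nu(E)>0$ such that
\[
b\le P_{z_0}-3\delta\quad\text{and}\quad b_\varepsilon\le\delta/9\qquad\text{on }E.
\]
In particular $m(E)=0$. The function $b-b_\varepsilon$, understood as the integral over $|z|\le1-\varepsilon$, is continuous. So it is at most $P_{z_0}-2\delta$ in a neighbourhood $U$ of $E$, and $b_\varepsilon\ge2\delta$ a.e.\ in $U$.

For $x\in U\setminus E$, let $y$ be a nearest point of $E$ and put $Q_x=\{z\in\D:|z-x|<|x-y|/2\}$. Outside $Q_x$ we have $P_z(x)\le9P_z(y)$, so these points contribute at most $\delta$ to $b_\varepsilon(x)$. Consequently
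\begin{equation}\label{local}
\int_{Q_x}P_z(x)\,d\sigma(z)\ge\delta\qquad\text{for a.e. }x\in U.
\end{equation}

\proofpart{3}{The energy estimate.}
Put $\tau=\nu|_E$. If $z\in Q_x$ and $\zeta\in E$, then $|\zeta-z|\le\frac32|\zeta-x|$. By \eqref{La},
\[
6a\Phi(V_\tau(x))\le L_{6a}(z)+(1-|z|)V_\tau(x)\le L_{6a}(z)+\tfrac94P\tau(z),\qquad z\in Q_x.
\]
Integrate this against $P_z(x)\,d\sigma(z)\,dm(x)$ and use \eqref{local}. We get
\[
6a\delta\int_U\Phi(V_\tau)\,dm\le\int L_{6a}\,d\sigma+\tfrac94\int_Eb\,d\nu<\infty.
\]
Since $V_\tau$ is bounded on $\T\setminus U$, the proof is complete.
\end{proof}

\subsection{Proof of cyclicity}
\begin{proof}[Proof of Theorem \ref{cyc}]
Suppose that $S_\mu$ is not cyclic in $\G_w$. By \eqref{incl} it is not cyclic in $\X_{1/2}$. Proposition \ref{resolvent}, with $a=1/400$, gives an obstruction $h\le P\mu$. Its least harmonic majorant is $P\nu$ for some $\nu\le\mu$. Propositions \ref{extract} and \ref{structure} now show that $\mu_P\ne0$.
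\end{proof}

\section{Proper shift invariant subspaces}
We next prove what is called the permanence property in \cite{Lim}.

\begin{thm}\label{perm}
Let $w$ be a weight, $B$ a Blaschke product and $\mu$ a singular measure. Then $[BS_{\mu_P}]_X\cap H^\infty=BS_{\mu_P}H^\infty$.
\end{thm}

\subsection{A Phragm\'en--Lindel\"of principle}
In inequalities between functions on $\D$, we abbreviate $\Lambda(1-|z|)$ to $\Lambda$.

\begin{lemma}\label{PL}
Let $\nu$ have finite energy. There is $\phi\ge0$ in $L^1(\T)$ with the following properties.
\begin{enumerate}
\item[(i)] $\min(P\nu,\Lambda)\le P\phi$ in $\D$.
\item[(ii)] Suppose that $u$ is subharmonic, $u\le\Lambda$, and $u+P\nu\le\Lambda+G+C$. Here $C\ge0$ is a constant, and $G\ge0$ satisfies $\int G(r\zeta)\,dm\to0$ as $r\to1$. Then $u+P\nu\le\Lambda+2P\phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z=(1-t)\zeta$, and let $x\in\T$ satisfy $|x-\zeta|\le t$. Then $|y-x|\le3|y-z|$ for all $y\in\T$, so $18V_\nu(x)\ge P\nu(z)/t$. By \eqref{Phi},
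\[
18\Phi(V_\nu(x))\ge\min(\Lambda(t),P\nu(z)).
\]
The arc formed by these points $x$ has harmonic measure at $z$ bounded below. Hence (i) holds with $\phi$ a constant multiple of $\Phi(V_\nu)$.

For (ii), let $U=\{P\nu>\Lambda\}$. Outside $U$ we have $P\nu\le P\phi$, and the conclusion follows. On $\partial U\cap\D$ we have $u+P\nu\le2\Lambda\le2P\phi$. So the function $q$, equal to $(u+P\nu-2P\phi)^+$ in $U$ and to $0$ elsewhere, is subharmonic in $\D$.

In $U$ we have $\Lambda\le P\phi$, and hence $q\le G+C$. By Chebyshev's inequality,
\[
\int_\T q(r\zeta)\,dm\le\int_\T G(r\zeta)\,dm+\frac{C\nu(\T)}{\Lambda(1-r)}\to0\qquad\text{as }r\to1.
\]
These means are non-decreasing in $r$, so $q=0$.
\end{proof}

\subsection{The permanence property}
\begin{proof}[Proof of Theorem \ref{perm}]
The inclusion $\supseteq$ is clear. Let $g\ne0$ be a bounded function in $[BS_{\mu_P}]_X$. Locally uniform convergence shows that $B$ divides $g$. By Proposition \ref{structure}, it remains to prove that $S_\nu$ divides $g$ for each $\nu\le\mu_P$ of finite energy.

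Choose polynomials $p_n$ with $g_n=p_nS_\nu\to g$ in $X$. Up to a constant factor, the $g_n$ satisfy the hypothesis of Lemma \ref{means}. For $\G_w$ we take $p=1$, and for $A^p_w$ we use that integral means increase. Thus there is an integer $k$ such that, with $\Lambda_*=\log(1/w_k)$,
\[
u_n:=\log|g_n|-P\psi_n\le\Lambda_*,
\]
where the $\psi_n\ge0$ are bounded in $L^2$. We may assume that $\psi_n\to\psi$ weakly.

The measure $\nu$ has finite energy for $w_k$, and $u_n+P\nu\le\log\|p_n\|_\infty$. Lemma \ref{PL}, applied to the weight $w_k$, gives $u_n+P\nu\le\Lambda_*+2P\phi$. In the limit,
\[
\log|g/S_\nu|\le\Lambda_*+2P\phi+P\psi.
\]
Since $g$ is bounded, we also have $\log|g/S_\nu|\le P\nu+C$ for some $C\geq0$. Part (i) of the lemma now gives $\log|g/S_\nu|\le P(C+\psi+3\phi)$. Hence $g/S_\nu\in\N_+$, so $S_\nu$ divides $g$.
\end{proof}

\section{Proof of main results}
\subsection{Subspaces generated by Nevanlinna functions}
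The reduction to inner functions follows the pattern of \cite{BBC,Bou,Lim}. The use of fractional powers goes back to \cite{Kor81}.

\begin{proof}[Proof of Theorem \ref{main}]
Write $f=f_1/f_2$, where $f_1=\mathcal O_1BS_\mu$, $f_2=\mathcal O_2S_\nu$, and $\mathcal O_1,\mathcal O_2$ are outer functions bounded by $1$. If $\tau_P=0$, then $S_\tau$ is cyclic in every $\G_{w^\varepsilon}$, by Theorem \ref{cyc}. It is then cyclic in $X$ as well, because $\G_{w^\varepsilon}\subseteq X$ continuously for small $\varepsilon>0$.

\proofpart{1}{The numerator and the denominator.}
Since $(\mu_C)_P=0$, the function $\mathcal O_1S_{\mu_C}$ is cyclic. Hence $[f_1]_X=[BS_{\mu_P}]_X$.

Approximating $f$ by polynomials, we see that $f_1=f_2f\in[S_{\nu_P}]_X$. Theorem \ref{perm} gives $\nu_P\le\mu$. As $\mu\perp\nu$, we get $\nu_P=0$, which proves (ii).

\proofpart{2}{The equality $[f]_X=[f_1]_X$.}
Clearly $f_1\in[f]_X$. For $0<\theta<1$ let $g_\theta=f_1/f_2^\theta$, so that $|g_\theta|\le\min(|f|,|f|^\theta)$. By Step 1, for each $\varepsilon>0$ there are polynomials $q_n$ with $q_nf_2^\theta\to1$ in $\G_{w^\varepsilon}$. We have
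\[
|q_nf_1-g_\theta|\le\|q_nf_2^\theta-1\|_{\G_{w^\varepsilon}}\,|f|^\theta\,w(1-|z|)^{-\varepsilon}.
\]
If $X=\G_w$, take $\varepsilon=1-\theta$. If $X=A^p_w$, take $\varepsilon p<1-\theta$ and apply H\"older's inequality. In both cases $q_nf_1\to g_\theta$ in $X$. As $\theta\to1$, dominated convergence gives $g_\theta\to f$ in $X$. Thus $f\in[f_1]_X$.

\proofpart{3}{Membership.}
Write a non-zero $g\in X\cap\N$ as $g_1/g_2$ in the same way. By Step 2, $g\in[BS_{\mu_P}]_X$ if and only if $g_1\in[BS_{\mu_P}]_X$. By Theorem \ref{perm}, this means that $BS_{\mu_P}$ divides $g_1$.
\end{proof}

Corollary \ref{KR} follows from Theorem \ref{main}, Proposition \ref{structure} and the formula $|S_\nu'|=2V_\nu$.

\begin{proof}[Proof of Corollary \ref{corBN}]
We must show that a non-zero measure of finite energy exists if and only if \eqref{BN} fails. A probability measure $\nu$ satisfies $V_\nu(r\zeta)\le(1-r)^{-2}$, with equality when $\nu=\delta_\zeta$. By Proposition \ref{structure}, a non-zero measure of finite energy therefore exists if and only if $\int_0^1\Phi'(t^{-2})t^{-2}dt<\infty$. After a change of variable and Fubini's theorem, this becomes $\int_1^\infty\Phi(s)s^{-3/2}ds<\infty$.

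For large $s$, let $t(s)$ solve $\Lambda(t)=st$. By \eqref{Phi}, $\Phi(s)\asymp s\,t(s)$, so the condition reads $\int^\infty t(s)s^{-1/2}ds<\infty$. Now $t<t(s)$ if and only if $s<\Lambda(t)/t$. By Fubini's theorem once more, the condition is equivalent to $\int_0^1\sqrt{\Lambda(t)/t}\,dt<\infty$.
\end{proof}

\subsection{The range of the entropy description}
\begin{proof}[Proof of Theorem \ref{entropy}]
We treat the three parts in turn.

\proofpart{1}{Proof of (i).}
By Proposition \ref{structure}, it suffices to consider a measure $\nu$ of finite energy. The function $t\mapsto\Phi'(v_\nu(\zeta,t)/4)$ is non-decreasing, so \eqref{wolff} shows that it is $o(t)$ for $\nu$-a.e.\ $\zeta$. Hence $\nu$ is concentrated on countably many compact null sets $E$, for each of which there is $\delta>0$ with
\[
\Phi'(v_\nu(\zeta,t)/4)\le\frac t{2\pi},\qquad\zeta\in E,\quad0<t<\delta.
\]
Let $x\notin E$ be close to $E$, with $s=V_\nu(x)<\infty$. Applying \eqref{v2} at a nearest point of $E$, we get $\Phi'(s/2)\le d_E(x)$. By \eqref{inf}, $\Phi(s/2)\le\Phi(s)-\frac s2\log(1/r_s)$. Concavity then gives
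\[
1-r_s\le\log(1/r_s)\le\Phi'(s/2)\le d_E(x).
\]
Thus $\Lambda(d_E(x))\le\Lambda(1-r_s)\le\Phi(V_\nu(x))$, and $E$ has finite $w$-entropy.

\proofpart{2}{Proof of (ii).}
Let $E$ have finite $w$-entropy and put $\nu=\mu|_E$. For large $n$, on the set $\{t_n\le d_E<t_{n-1}\}$, the estimate \eqref{Phi} gives
\[
\Phi(V_\nu)\le2^{n+k}+2t_{n+k}V_\nu\le2^{k+1}\Lambda(d_E)+2t_{n+k}V_\nu.
\]
By Fubini's theorem, $\int_{\{d_E\ge t_n\}}V_\nu\,dm\lesssim\nu(\T)/t_n$. Summing over $n$ and using \eqref{ent}, we get $\E(\nu)<\infty$. Hence $\nu\le\mu_P$.

\proofpart{3}{Construction of the measure in (iii).}
Since \eqref{ent} fails, there are finite sets $J_1,J_2,\dots$ of large integers, each to the right of the previous one, with
\[
1\le\sum_{n\in J_k}t_{n+k}/t_n\le2.
\]
For $n\in J_k$ put $\ell_n=2^{-n-k}t_{n+k}/t_n$. Summing over $n\in\bigcup_kJ_k$, we have $\sum_n2^n\ell_n<\infty$. Define
\[
\ell(t)=t+\sum_n\ell_n\min(1,t/t_n),\qquad0<t\le1.
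\]
This function is continuous and increasing, $\ell(0+)=0$, and $\ell(t)/t$ is non-increasing. So the sequence $\log_2(2^j\ell(2^{-j}))$ has increments in $[0,1]$. Let $Z$ be the set of $j\ge1$ at which its integer part increases. Then
\[
N_j:=2^{\#(Z\cap[1,j])}\asymp2^j\ell(2^{-j}).
\]

Let $\mu$ be the distribution of $\exp(2\pi i\sum_{j\in Z}\epsilon_j2^{-j})$, where the $\epsilon_j$ are independent and uniform on $\{0,1\}$. Let $E$ be its support. For each $j$, the measure $\mu$ is a sum of $N_j$ pieces of mass $1/N_j$, carried by distinct closed dyadic arcs of length $2^{-j}$. Hence $m\{d_E<t\}\lesssim\ell(t)$, and in particular $m(E)=0$. By Fubini's theorem and \eqref{Dini},
\[
\int_\T\Lambda(d_E)\,dm\lesssim1+\int_0^1\ell\,|d\Lambda|\lesssim1+\sum_n\frac{\ell_n}{t_n}\int_0^{t_n}\Lambda\,dt\lesssim1+\sum_n2^n\ell_n<\infty.
\]

\proofpart{4}{Proof that $\mu_P=0$.}
Let $0\ne\nu\le\mu$. Below, $c>0$ denotes small constants which may depend on $\nu$. At least $\nu(\T)N_j/2$ of the arcs above have $\nu$-measure at least $\nu(\T)/(2N_j)$. On these arcs $V_\nu\ge c4^j/N_j$. Therefore
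\[
m\Big\{V_\nu\ge\frac c{t\ell(t)}\Big\}\ge c\,\ell(t),\qquad0<t\le1.
\]
Let $n\in J_k$. Since $\ell(t_n)\ge\ell_n$, there is $t\le t_n$ with $t\ell(t)=t_n\ell_n=2^{-n-k}t_{n+k}$, and then $\ell(t)\ge\ell_n$. By \eqref{Phi}, it follows that $m\{\Phi(V_\nu)\ge c2^{n+k}\}\ge c\ell_n$. The integers $n+k$, with $n\in J_k$ and $k\ge1$, are all distinct. Hence
\[
\E(\nu)\gtrsim\sum_k\sum_{n\in J_k}2^{n+k}\ell_n=\sum_k\sum_{n\in J_k}\frac{t_{n+k}}{t_n}=\infty.
\]
Thus $\mu_P=0$, and $S_\mu$ is cyclic by Theorem \ref{main}.
\end{proof}

\section{Cyclic vectors beyond the Nevanlinna class}
For $f\notin\N$, there is no immediate reason for an obstruction to have a harmonic majorant in $\D$. We show that a part of it always does.

\subsection{Hyperbolic distortion and harmonic majorants}
For an analytic map $\varphi:\D\to\D$, put
\[
D\varphi(z)=\frac{(1-|z|^2)|\varphi'(z)|}{1-|\varphi(z)|^2}.
\]
We use the following theorem of Gumenyuk, Kourou, Moucha and Roth. As they note, it was also proved by Ivrii and Urba\'nski.

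\begin{thm}[Theorem 2 in \cite{GKMR}]\label{GKMR}
An analytic map $\varphi:\D\to\D$ has a finite angular derivative at $\xi\in\T$, in the sense of Carath\'eodory, if and only if
\[
\int_0^1(1-D\varphi(r\xi))\frac{dr}{1-r}<\infty.
\]
\end{thm}

\begin{prop}\label{majorant}
Let $f$ be zero-free with $u=\log|f|\le L_1$. If $f$ has an obstruction (with $a=1$), then it has one which admits a harmonic majorant in $\D$.
\end{prop}
\begin{proof}
Let $h$ be an obstruction on the component $\Omega$. Let $\Omega'$ be the component of $\{u<0\}$ containing $\Omega$. It is simply connected. Take conformal maps $\varphi:\D\to\Omega$ and $\chi:\D\to\Omega'$ with $\varphi(0)=\chi(0)=z_0$, and put $\iota=\chi^{-1}\circ\varphi$.

Write $h\circ\varphi=P\rho$. For a Borel set $J\subseteq\T$, let $h_J$ equal $P(\rho|_J)\circ\varphi^{-1}$ in $\Omega$ and $0$ elsewhere. Then $0\le h_J\le h$, and $h_J$ is an obstruction if $\rho(J)>0$.

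\proofpart{1}{The map $\iota$ has finite angular derivatives on a set of positive $\rho$-measure.}
The function $h_J\circ\chi$ is subharmonic and is majorized by $-u\circ\chi$. The value at $0$ of its least harmonic majorant is
\[
\tau(J)=\lim_{r\to1}\int_\T h_J(\chi(r\zeta))\,dm.
\]
Thus $\tau$ is finitely additive and $\tau(\T)\le|u(z_0)|$. By Harnack's inequality,
\[
P(\rho|_J)(z)=h_J(\chi(\iota(z)))\le\frac{2\tau(J)}{1-|\iota(z)|}.
\]

Put $M=2|u(z_0)|/\rho(\T)$ and divide $\T$ into $n$ equal arcs. Let $A_n$ be the union of those arcs $J$ with $\rho(J)>0$ and $\tau(J)\le M\rho(J)$. Then $\rho(A_n)\ge\rho(\T)/2$. If $\xi$ lies in such an arc and $z=(1-1/n)\xi$, then $P(\rho|_J)(z)\gtrsim n\rho(J)$. Therefore
\[
1-|\iota(z)|\lesssim M(1-|z|).
\]
By the Julia--Carath\'eodory theorem, $\iota$ has a finite angular derivative at each point of $\limsup_nA_n$. This set has $\rho$-measure at least $\rho(\T)/2$.

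\proofpart{2}{The inequality $1-D\varphi\le100(1-D\iota)$.}
Let $\kappa_0$, $\kappa_1$ and $\kappa_2$ be the densities of the hyperbolic metrics of $\D$, $\Omega'$ and $\Omega$, normalized by $\Delta\log\kappa_j=\kappa_j^2$. For $z\in\Omega$, the first inequality in \eqref{harnack} shows that $u<0$ on $D_z$, so $D_z\subseteq\Omega'$. Hence
\[
\kappa_1(z)\le\frac8{1-|z|}\le8\kappa_0(z),\qquad z\in\Omega.
\]

Put $\varepsilon=1/100$, and define $\kappa$ in $\Omega$ by
\[
\kappa^{-2}=\varepsilon\kappa_0^{-2}+(1-\varepsilon)\kappa_2^{-2}.
\]
Then $\log\kappa$ is a concave function of $(\log\kappa_0,\log\kappa_2)$. The chain rule gives
\[
\Delta\log\kappa\le\varepsilon\frac{\kappa^2}{\kappa_0^2}\Delta\log\kappa_0+(1-\varepsilon)\frac{\kappa^2}{\kappa_2^2}\Delta\log\kappa_2=\kappa^2.
\]
So $\Delta\log(\kappa_1/\kappa)\ge\kappa_1^2-\kappa^2$, and $q=\log^+(\kappa_1/\kappa)$ is subharmonic in $\Omega$. It is bounded, because $\kappa\ge\kappa_0$.

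At points of $\partial\Omega\cap\D$ we have $\kappa_2\to\infty$, so $\kappa/\kappa_0\to10$ and $q\to0$. By \eqref{inside}, the bounded subharmonic function $q\circ\varphi$ has radial limit zero a.e. Thus $q=0$. By the inequality between power means,
\[
\kappa_1\le\kappa\le\varepsilon\kappa_0+(1-\varepsilon)\kappa_2.
\]
Since $D\iota=(\kappa_1/\kappa_2)\circ\varphi$ and $D\varphi=(\kappa_0/\kappa_2)\circ\varphi$, the claim follows.

\proofpart{3}{Conclusion.}
By Steps 1 and 2 and Theorem \ref{GKMR}, there is a Borel set $A$ with $\rho(A)>0$ on which the angular derivative of $\varphi$ is bounded in modulus by some $M'$. Julia's lemma gives $P_z(\xi)\le M'P_{\varphi(z)}(\varphi(\xi))$ for $\xi\in A$ and $z\in\D$. Integrating over $A$, we obtain
\[
h_A(z)\le M'\int_AP_z(\varphi(\xi))\,d\rho(\xi),\qquad z\in\D.
\]
The right-hand side is harmonic in $\D$.
\end{proof}

\subsection{Division by a singular inner function}
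\begin{proof}[Proof of Theorem \ref{algebra}]
Clearly (b) implies (a). If \eqref{BN} holds, the proof of Corollary \ref{corBN} shows that $\nu_P=0$ for all $\nu$, so the last assertion follows from the equivalence. Steps 1 and 2 prove that (c) implies (b), and Step 3 that (a) implies (c).

\proofpart{1}{Division up to an outer factor.}
Suppose that $f$ is zero-free and that (b) fails. Replacing $w$ by some $w_n$ changes neither $\K_w$ nor the decomposition \eqref{PC}. So we may assume that $\|f\|_{\G_w}\le1$. Then $u=\log|f|$ satisfies $u\le\Lambda$, and also $u\le L_1$ by \eqref{three}.

By \eqref{incl}, $f$ is not cyclic in $\X_{200}$. Propositions \ref{resolvent} and \ref{majorant} give an obstruction $h$ with a least harmonic majorant $P\nu_0$. The function $G=P\nu_0-h$ is non-negative, and its circular means tend to zero. By Proposition \ref{extract}, there is a non-zero $\nu_1\le\nu_0$ of finite energy. Since $u+h\le\max(u,0)\le\Lambda$, we have $u+P\nu_1\le\Lambda+G$. Lemma \ref{PL} yields
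\[
u+P\nu_1\le\Lambda+2P\phi\qquad\text{for some }\phi\in L^1,\ \phi\geq0.
\]

\proofpart{2}{Removing the outer factor.}
The measure $\nu_1$ is singular. So for $\nu_1$-a.e.\ $\zeta$ we have $\int_I\phi\,dm=o(\nu_1(I))$ as the arcs $I$ centred at $\zeta$ shrink. Hence there is a compact set $E$ with $\nu_1(E)>0$ such that $2P\phi\le\frac12P\nu_1+C$ on all radii ending in $E$. That is,
\begin{equation}\label{radial}
\Lambda(1-r)-u(r\zeta)\ge\tfrac12P\nu_1(r\zeta)-C,\qquad\zeta\in E,\quad0\le r<1.
\end{equation}

Put $\nu=\nu_1|_E$. Given $z\in\D$, let $\zeta$ be a nearest point of $E$, and set
\[
t=1-|z|,\qquad d=\min(1,|z-\zeta|)\ge t,\qquad z'=(1-d)\zeta.
\]
For $y\in E$ we have $|y-z'|\le3|y-z|$, and so $P\nu(z)\le18(t/d)P\nu_1(z')$.

The harmonic function $H=\Lambda(t/2)-u$ is non-negative in the disc of radius $1-t/2$ about the origin. The distance to the boundary of this disc is $t/2$ for $z$ and at least $d/2$ for $z'$, while $|z-z'|\le2d$. The invariant form of Harnack's inequality therefore gives $H(z)\gtrsim(t/d)H(z')$. By \eqref{radial}, $H(z')\ge\frac12P\nu_1(z')-C$. Combining these estimates, we find constants $c,C'>0$ with
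\[
u(z)+cP\nu(z)\le\Lambda(t/2)+C',\qquad z\in\D.
\]
Thus $f/S_{c\nu}\in\G_{w_2}$. As $c\nu$ is non-zero and has finite energy, (c) fails.

\proofpart{3}{Proof that (a) implies (c).}
A cyclic function has no zeros, since point evaluations are continuous. Suppose that $f=gS_\nu$ with $g\in\K_w$ and $\nu_P\ne0$. By Proposition \ref{structure}, we may assume that $\nu\ne0$ has finite energy. It then has finite energy for every $w_n$.

Choose $s_n\uparrow\infty$ with
\[
\int_{\{V_\nu>s_n\}}\Phi_{w_n}(V_\nu)\,dm\le2^{-n}.
\]
Choose $\delta_n\downarrow0$ so that, for $0<s\le s_{n+1}$, the infimum defining $\Phi_{w_n}(s)$ is attained with $1-r\ge\delta_n$. Let $k(t)\ge1$ be continuous and non-increasing with $k(\delta_n)=n$, and put
\[
\widetilde w(t)=w(t/k(t))^{k(t)}.
\]
This is a weight, and $\widetilde w\ge w_n$ on $[\delta_n,1]$. So $\Phi_{\widetilde w}\le\Phi_{w_n}$ on $(0,s_{n+1}]$, and $\nu$ has finite energy for $\widetilde w$. By Theorem \ref{perm}, the subspace $[S_\nu]_{\G_{\widetilde w}}$ does not contain $1$.

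For each $n$ we have $\widetilde w\le w_n$ near $0$, so $\K_w$ embeds continuously in $\G_{\widetilde w}$. Since $f=gS_\nu\in[S_\nu]_{\G_{\widetilde w}}$, the function $f$ is not cyclic in $\K_w$.
\end{proof}

\end{document}
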